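\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Lem}{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\bb}{\mathbb}
\newcommand{\mr}{\mathrm}
\newcommand{\E}{\mathcal E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Yang--Mills Minimizers with Arbitrary\\ Closed Singular Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Above dimension four, a connection which minimizes the Yang--Mills
energy can be singular. Its singular set is known to be small, but
little is known about its shape. We show that, for $N\ge 12$, every
closed subset of $\bb R^{N-11}$ is the singular set of an energy
minimizing $\mr{SO}(10)$ connection in dimension $N$, for a smooth
metric arbitrarily close to the flat one. At each singular point the
connection is modelled on the generalized Dirac monopole in dimension
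ten.
\end{abstract}

\section{Introduction}

The Yang--Mills problem asks for the critical points of the energy
$\int|F_A|^2$, where $A$ is a connection on a Riemannian manifold of
dimension $N$ and $F_A$ is its curvature. When $N>4$, singularities
cannot be avoided, even for minimizers.

Much is known about the size of the singular set. For a stationary
admissible connection it has $(N-4)$-dimensional Hausdorff measure
zero, by the work of Tian \cite{Tian}, Tao--Tian \cite{TT} and
Meyer--Rivi\`ere \cite{MR}. In dimension five, Petrache and Rivi\`ere
\cite{PR} proved that minimizers have isolated singularities, and
Petrache \cite{P} showed that such singularities occur; see \cite{HLW}
for recent stationary examples. The Hermitian Yang--Mills connections
of Bando and Siu \cite{BS} are singular along complex subvarieties. In
all the examples known to us, the singular set is a locally finite
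union of submanifolds.

Must it always be so, or can a minimizer be singular on a Cantor set,
or on a set of fractional dimension? For minimal submanifolds this is
an old question. Simon \cite{Simon} answered it for stable minimal
hypersurfaces, and Liu \cite{Liu} for area minimizing currents of
higher codimension: for suitable smooth metrics, fractal singular sets
do occur. As far as we know, the question has remained open in gauge
theory, for minimizers and even for stationary connections. In this
paper we show that fractal singular sets occur there too.

The key ingredient comes from Meng's work on the MICZ-Kepler problems
\cite{Meng,Meng2}. Meng observed that the monopoles of Dirac and Yang
do not depend on the Hopf bundles. They are the Levi-Civita spin
connection of the cylindrical metric $dx^2/|x|^2$ on
$\bb R^D\setminus\{0\}$, so they exist for every $D\ge3$. They also
satisfy the Yang--Mills equation \cite[Lemma 1]{Meng}. The rotation
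invariant $\mr{SO}(D)$ deformations of this \emph{generalized Dirac
monopole} are described by a function $w(r)$ with
\begin{equation}\label{ode}
w''+\frac{D-3}{r}\,w'+\frac{D-2}{r^2}\,w(1-w^2)=0,
\end{equation}
and the monopole itself is $w=0$. The indicial equation for
$w\sim r^{-\gamma}$ is
$$
\gamma^2-(D-4)\gamma+(D-2)=0 .
$$
Its roots are real only when $D\ge10$, which is past the dimensions
$3$, $5$, $9$ of the Hopf bundles. For $D=10$ they are $2$ and $4$, and
Eq.~(\ref{ode}) has the solutions
\begin{equation}\label{explicit}
w=\frac{\Lambda}{\Lambda+r^2},\qquad \Lambda\ge0 .
\end{equation}
The connection is smooth for $\Lambda>0$ and is the monopole for
$\Lambda=0$. Our plan is to let $\Lambda$ depend on further variables
and vanish exactly on a given closed set.

\vskip 10pt In section 2, we give the definitions and state the main
results. In section 3, we list and prove the identities for the
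monopole and its deformations that are needed later. In section 4, we
construct the connection and the metric. In section 5, we show that the
connection minimizes the energy. The existence of one auxiliary
solution is proved in the appendix.

\vskip 10pt Several ideas are borrowed. Resolving a singular solution
away from a closed set, and absorbing a very small error in the metric,
is the strategy of Simon \cite{Simon}. It does not apply directly to
the monopole, because $w=0$ remains a solution for every rotation
invariant metric. We therefore first deform the monopole to a solution
with a smaller singular set, in the spirit of Sz\'ekelyhidi's minimal
hypersurfaces with cylindrical tangent cones \cite{Sz}. The use of
Hardy's inequality to prove minimality goes back to J\"ager and Kaul
\cite{JK}. The ansatz behind Eq.~(\ref{ode}) and the role of dimension
ten are familiar from the Yang--Mills flow, see for example
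\cite{Gastel}; we claim no novelty for Eq.~(\ref{ode}) or
Eq.~(\ref{explicit}).

\section{The main results}

Let $k\ge1$ and $N=11+k$. A point of $\bb R^N$ is written as $(x,t,y)$
with $x\in\bb R^{10}$, $t\in\bb R$ and $y\in\bb R^k$. The Euclidean
metric is denoted by $g_0$, and
$$
\Omega=\{|x|<1,\ |t|<1\}\times\bb R^k .
$$
On $\mr{so}(10)$ we use the inner product
$\langle X,Y\rangle=\frac12\mr{tr}\,X^TY$.

\begin{Def}
A connection with singularities on $\Omega$ is a smooth $\mr{SO}(10)$
connection $B$ on some bundle over $\Omega\setminus S$, where $S$ is
closed in $\Omega$, $\Ha^{N-3}(S)=0$, and $|F_B|^2$ is locally
integrable on $\Omega$. Its singular set consists of the points near
which it has no smooth extension in any gauge.
\end{Def}

This class contains the admissible connections of \cite{Tian}, for
which $\Ha^{N-4}(S)$ is locally finite.

\begin{Def}
A connection with singularities $A$ is energy minimizing for a metric
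$g$ if
\begin{equation}\label{min}
\int_Z|F_A|_g^2\,dv_g\le\int_Z|F_B|_g^2\,dv_g
\end{equation}
whenever $Z\subset\Omega$ is compact and $B$ is a connection with
singularities which is isomorphic to $A$ outside $Z$.
\end{Def}

No symmetry is required of $B$, and inside $Z$ both its bundle and its
singularities are free. In particular $B$ may be the pullback of $A$ by
a compactly supported diffeomorphism, so a minimizer is stationary.

\begin{Th}\label{main}
Let $K\subset\bb R^k$ be a nonempty closed set, $m$ a positive integer
and $\delta>0$. There are a smooth metric $g$ and a connection with
singularities $A$ on $\Omega$ with the following properties:

1) $\|g-g_0\|_{C^m(\Omega)}<\delta$;

2) The singular set of $A$ is exactly $\{0\}\times\{0\}\times K$, and
$A$ is a smooth Yang--Mills connection for $g$ on its complement;

3) $A$ is energy minimizing for $g$, and equality holds in
Eq.~(\ref{min}) only if $B$ is gauge equivalent to $A$ outside a closed
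set of measure zero;

4) At every singular point, the rescalings of $A$ converge smoothly on
$\{x\ne0\}$ to the generalized Dirac monopole of $\bb R^{10}$, pulled
back to $\bb R^N$.
\end{Th}

Taking for $K$ a suitable Cantor set or a point, we obtain at once the
following.

\begin{Th}
Let $N\ge12$. For smooth metrics arbitrarily close to $g_0$, each of
the following occurs as the singular set of an energy minimizing
connection:

1) A Cantor set of any prescribed Hausdorff dimension in $[0,N-11]$;

2) A Cantor set of positive $(N-11)$-dimensional measure;

3) A single point, at which the tangent connection is singular along a
plane of dimension $N-10$.
\end{Th}

We do not claim that the codimension $11$ is optimal. The metric is
$C^\infty$ but in general not real analytic, and we have no result on
fractal singular sets for analytic metrics.

\section{Generalized Dirac monopoles}

Put $z=(t,y)$, $r=|x|$, $s=r^2$ and $\nu=x/r$, viewed as a column
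vector. On the product bundle with fibre $\bb R^{10}$, let
$$
\Theta=\nu\,d\nu^T-d\nu\,\nu^T=\frac{x\,dx^T-dx\,x^T}{r^2}.
$$
The connection $d+\Theta$ makes $\nu$ parallel and induces the
Levi-Civita connection on $\nu^\perp=T\mr S^9$. So it is the
Levi-Civita connection of the cylindrical metric, that is, the
generalized Dirac monopole in the vector representation. We deform it
by a function $w(r,z)$:
\begin{equation}\label{ansatz}
A=(1-w)\,\Theta=\phi\,(x\,dx^T-dx\,x^T),\qquad w=1-s\phi .
\end{equation}
Thus $A$ is smooth wherever $\phi$ is. The metrics we use are
\begin{equation}\label{metric}
g=e^{2\alpha}(dr^2+dz^2)+e^{2\beta}r^2g_{\mr S^9},
\end{equation}
where $\alpha$, $\beta$ are functions of $(r,z)$. We set
\begin{equation}\label{pq}
1+p=e^{k\alpha+7\beta},\qquad 1+q=e^{(k+2)\alpha+5\beta}.
\end{equation}
Since $7(k+2)-5k\neq0$, any $p,q>-1$ determine $\alpha$ and $\beta$.

It is convenient to regard a function of $(r,z)$ also as a rotation
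invariant function on $\bb R^{12}\times\bb R^{k+1}$. Smoothness has the
same meaning in both pictures, namely that the even extension in $r$ is
smooth. The symbol $\nabla$ is the flat gradient, and
$$
\Delta=\partial_r^2+\frac{11}{r}\partial_r+\Delta_z
$$
is always the Laplacian of the second picture.

\begin{Lem}\label{identities}
For the connection in Eq.~(\ref{ansatz}), the following hold.

1) The curvature is
\begin{equation}\label{curv}
F_A=-dw\wedge\Theta+(1-w^2)\,d\nu\wedge d\nu^T .
\end{equation}

2) On $\{r>0\}$, $A$ is Yang--Mills for the metric (\ref{metric}) if
and only if
\begin{equation}\label{YM}
(1+p)\,\E(w)+\nabla p\cdot\nabla w+\frac{8(q-p)}{s}\,w(1-w^2)=0,
\end{equation}
where
$$
\E(w)=\partial_r^2w+\frac7r\partial_rw+\Delta_zw+\frac8s\,w(1-w^2).
$$

3) If $\phi=1/(s+v)$, then
\begin{equation}\label{phi}
-\frac{\E(w)}{s}=\Delta\phi+24\phi^2-8s\phi^3=-\frac{Q(v)}{(s+v)^3},
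\end{equation}
where
$$
Q(v)=(s+v)\Delta v-8r\partial_rv-2|\nabla v|^2 .
$$

4) Let $e_1,\dots,e_{10}$ be an orthonormal basis of $\bb R^{10}$ and
$e_{ij}=e_ie_j^T-e_je_i^T$. For all $a_1,\dots,a_9\in\mr{so}(10)$,
\begin{equation}\label{alg}
\Big|\sum_{i,j=1}^9\langle e_{ij},[a_i,a_j]\rangle\Big|
\le8\sum_{i=1}^9|a_i|^2 .
\end{equation}
\end{Lem}

Every constant solves $Q(v)=0$; these are the solutions
(\ref{explicit}).

\subsection{Proof of Lemma \ref{identities}}

{\bf Proof of part 1)}. From $\nu^Td\nu=0$ we get
$d\Theta=2\,d\nu\wedge d\nu^T$ and
$\Theta\wedge\Theta=-d\nu\wedge d\nu^T$. Now use
$2(1-w)-(1-w)^2=1-w^2$.

{\bf Proof of part 2)}. Both $A$ and $g$ are $\mr O(10)$ invariant,
hence so is $d_A^*F_A$. Under the stabilizer $\mr O(9)$ of a point with
$r>0$, the tangent space is $\bb R^9$ plus a trivial representation,
and $\mr{so}(10)=\Lambda^2\bb R^9\oplus\bb R^9$. By Schur's lemma,
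$d_A^*F_A$ is a function of $(r,z)$ times $\Theta$. It therefore
vanishes if and only if the energy is critical under variations of $w$.
By part 1), the energy is a constant times
$$
\int\Big((1+p)\,r^7|\nabla w|^2+4(1+q)\,r^5(1-w^2)^2\Big)\,dr\,dz,
$$
and Eq.~(\ref{YM}) is its Euler--Lagrange equation.

{\bf Proof of part 3)}. We have
$$
\Big(\partial_r^2+\frac7r\partial_r+\Delta_z\Big)(s\phi)
=s\Delta\phi+16\phi,\qquad
w(1-w^2)=2s\phi-3s^2\phi^2+s^3\phi^3,
$$
which gives the first equality. For $u=s+v$, the middle term of
Eq.~(\ref{phi}) is $-u^{-3}(u\Delta u-2|\nabla u|^2-24u+8s)$. Insert
$\Delta s=24$ and $|\nabla s|^2=4s$.

{\bf Proof of part 4)}. In terms of matrix entries, the sum equals
$$
\sum\Big((a_j)_{il}(a_i)_{jl}-(a_i)_{il}(a_j)_{jl}\Big),
$$
taken over distinct $i,j,l$ with $i,j\le9$ and $l\le10$. Bound each
product by half the sum of the two squares. Then a square
$(a_i)_{il}^2$ gets total weight at most $8$, and a square
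$(a_j)_{il}^2$ with $j\notin\{i,l\}$ gets total weight at most $2$.
Since $|a_j|^2=\sum_{i<l}(a_j)_{il}^2$, Eq.~(\ref{alg}) follows.

\section{The construction}

Let
$$
\varrho=(s+t^2)^{1/2},\qquad \omega_0=s+t^4,\qquad
P=t^4-\frac32\,t^2s+\frac18\,s^2 .
$$
For $\varrho\le1$ we have $\varrho^4/2\le\omega_0\le\varrho^2$. The
linear part of $Q$ is $s(\partial_r^2+\frac3r\partial_r+\Delta_z)$, and
it annihilates $P$. The next lemma, proved in the appendix, corrects
$P$ to an exact solution.

\begin{Lem}\label{background}
There is a $C^2$ function $v_0(r,t)$ on a ball $\{\varrho<\varrho_0\}$,
smooth for $\varrho>0$, such that $Q(v_0)=0$ and
\begin{equation}\label{v0}
|v_0-P|+\omega_0^{1/2}|\nabla(v_0-P)|+\omega_0|\nabla^2(v_0-P)|
\le C\varrho^5 .
\end{equation}
\end{Lem}

Put $u_0=s+v_0$, $\phi_0=1/u_0$ and $w_0=1-s\phi_0=v_0/u_0$. After
decreasing $\varrho_0$, Eq.~(\ref{v0}) gives
\begin{equation}\label{u0}
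u_0=(1+O(\varrho))\,\omega_0>0\ \ (\varrho>0),\qquad
|\nabla v_0|\le C\omega_0^{3/4},\qquad
|\Delta v_0|\le C\omega_0^{1/4}.
\end{equation}
So $w_0$ defines a Yang--Mills connection for $g_0$ which is smooth
outside $\{x=0,\ t=0\}$. We also have
\begin{equation}\label{nondeg}
|w_0|+|\nabla w_0|\ge c\,r^4 .
\end{equation}
Indeed, if $r\le|t|/2$, then $P\ge\frac58t^4$, so $v_0\ge c\varrho^4$.
If $r\ge|t|/2$, then $\omega_0\ge\varrho^2/5$. Moreover
$|P|+\varrho|\nabla P|\ge c\varrho^4$, because
$1-\frac32\tau+\frac18\tau^2$ has simple roots. Hence
$|v_0|+\varrho|\nabla v_0|\ge c\varrho^4$ by Eq.~(\ref{v0}). In both
cases Eq.~(\ref{nondeg}) follows from $v_0=u_0w_0$.

We now remove the singularity at all points with $y\notin K$. There are
three small parameters, chosen in the order $\eta$, $\ep$, $\mu$. We
always assume $\ep^{1/4}\ll\eta$ and $\mu\le\ep^4$. Unless we say
otherwise, $C$ and $c$ depend only on $k$, and so will $\eta$ and
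$\ep$. We work on
$$
\Omega_\ep=\{r<\ep,\ |t|<\ep\}\times\bb R^k
$$
and rescale at the end. We fix a smooth cutoff function $\chi$ with
values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{The smoothing}

By the regularized distance theorem \cite[Chapter VI, \S2]{Stein},
there is a smooth function $d:\bb R^k\setminus K\to(0,1]$, comparable
to $\min(1,\mr{dist}(y,K))$, with $|\nabla^jd|\le C_jd^{1-j}$. The
constants do not depend on $K$. Define
$$
\psi=\mu\,e^{-1/d},\qquad \sigma=\ep^2d^4,\qquad \omega=s+t^4+\psi,
$$
and consider the open set
$$
T=\{y\notin K,\ s<\sigma(y),\ |t|<2\ep\}
\subset\bb R^{12}\times\bb R^{k+1}.
$$
On $T$ we have $\omega\le C\ep^2$ and $\psi/\sigma\le C\ep^2$.

\begin{Lem}\label{smoothing}
The equation $\Delta\phi+24\phi^2-8s\phi^3=0$ has a smooth positive
solution $\phi_1(r,z)$ on $T$ with
\begin{equation}\label{pinch}
|1/\phi_1-u_0-\psi|\le3\eta\psi .
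\end{equation}
\end{Lem}

\begin{proof}
Let $h=\omega^{1/8}+s/\sigma$, so that $0\le h\le2$. Put
$$
f_\pm=\psi\big(1\pm\eta(3-h)\big),\qquad u_\pm=u_0+f_\pm .
$$
These are positive $C^2$ functions on $T$. By Eq.~(\ref{u0}),
$u_\pm=(1+O(\eta))\omega$, so we may assume $u_\pm\ge0.9\,\omega$. Drop
the subscript $\pm$ and let
$$
M=u\Big(\partial_r^2+\frac{11}r\partial_r\Big)-8r\partial_r .
$$
Since $Q(v_0)=0$,
\begin{equation}\label{expand}
Q(v_0+f)=Mf+u\Delta_zf+f\Delta v_0-4\nabla v_0\cdot\nabla f
-2|\nabla f|^2 .
\end{equation}
The main term is $Mf_\pm=\mp\eta\psi Mh$. We compute
\begin{eqnarray*}
M\omega^{1/8}&=&\frac18\,\omega^{1/8}
\Big(\frac u\omega\Big(24-\frac72\,\frac s\omega\Big)
-16\,\frac s\omega\Big)\ \ge\ \frac14\,\omega^{1/8},\\
Ms&=&24u-16s\ \ge\ 5\omega .
\end{eqnarray*}
Hence $Mh\ge\frac14(\omega^{1/8}+\omega/\sigma)$.

For the other terms, the definitions give
\begin{gather*}
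|\partial_rf|+|\partial_tf|\le C\psi\,(\omega^{-3/8}+\omega^{1/2}/\sigma),
\qquad |\partial_t^2f|\le C\psi\,\omega^{-3/8},\\
|\nabla_yf|\le C\psi\,d^{-2},\qquad |\nabla_y^2f|\le C\psi\,d^{-4}.
\end{gather*}
Using $d^{-4}=\ep^2/\sigma$, $\psi\le\omega$, Eq.~(\ref{u0}) and the
fact that $v_0$ does not depend on $y$, we obtain
\begin{eqnarray*}
|u\Delta_zf|&\le&C\psi\,(\omega^{5/8}+\ep^2\omega/\sigma),\\
|f\Delta v_0|&\le&C\psi\,\omega^{1/4},\\
|\nabla v_0\cdot\nabla f|&\le&C\psi\,(\omega^{3/8}+\omega^{5/4}/\sigma),\\
|\nabla f|^2&\le&C\psi\,\big(\omega^{1/4}+(\psi/\sigma+\ep^2)\,\omega/\sigma\big).
\end{eqnarray*}
Their sum is at most $C\ep^{1/4}\psi(\omega^{1/8}+\omega/\sigma)$. As
$\ep^{1/4}\ll\eta$, the main term decides the sign in
Eq.~(\ref{expand}):
$$
Q(v_0+f_+)\le0\le Q(v_0+f_-).
$$

By Eq.~(\ref{phi}), $1/u_+$ is a subsolution and $1/u_-$ is a
supersolution, and $1/u_+\le1/u_-$. Exhaust $T$ by bounded smooth
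rotation invariant open sets. On each of them, monotone iteration
\cite{Sat} gives a rotation invariant solution between $1/u_+$ and
$1/u_-$. By interior elliptic estimates, a subsequence converges to the
required $\phi_1$.
\end{proof}

We need two derivative estimates on the smaller set
$$
T'=\{y\notin K,\ s\le\sigma/2,\ |t|\le\ep\}.
$$
A ball of radius $c\sqrt\sigma$ centred in $T'$ lies in $T$. On it,
$d$, $\sigma$ and $\psi$ change only by a factor $1+O(\ep)$.

First, fix a point of $T'$, let $\Lambda$ be the value of $t^4+\psi$
there, and let $\ell=c\min(\sqrt\omega,\sqrt\sigma)$. On the ball of
radius $\ell$, $t^4+\psi$ varies by at most $C\ep^{1/2}\omega$. Compare
$\phi_1$ with the exact solution $\phi_*=1/(s+\Lambda)$. On this ball,
Eqs.~(\ref{u0}), (\ref{pinch}) and the equation give
$$
|\phi_1-\phi_*|\le C\eta/\omega,\qquad
|\Delta(\phi_1-\phi_*)|\le C\eta/\omega^2 .
$$
Thus $|\nabla(\phi_1-\phi_*)|\le C\eta/(\omega\ell)$ at the centre. Now
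$\nabla_z\phi_*=0$, $s\le\omega$ and $r\le C\ell$. So
$w_1=1-s\phi_1$ satisfies
\begin{equation}\label{grad}
r|\nabla_zw_1|\le C\eta,\qquad r|\nabla w_1|\le C\qquad\hbox{on }T'.
\end{equation}
The same bounds hold for $w_0$ on $\Omega_\ep$, directly from
Eq.~(\ref{u0}).

Second, at a point of $T'$ with $\omega_0>0$, let
$\ell_0=c\min(\sqrt{\omega_0},\sqrt\sigma)$. On the ball of radius
$\ell_0$, both $\phi_0$ and $\phi_1$ are solutions bounded by
$C/\omega_0$, so their $j$-th derivatives are
$O(\omega_0^{-1}\ell_0^{-j})$. Their difference is at most
$C\psi/\omega_0^2$ and solves the linear equation
$$
\Big(\Delta+24(\phi_0+\phi_1)-8s(\phi_0^2+\phi_0\phi_1+\phi_1^2)\Big)
(\phi_1-\phi_0)=0 .
$$
Interior estimates therefore give
\begin{equation}\label{diff}
|\nabla^j(\phi_1-\phi_0)|\le C_j\,\psi\,\omega_0^{-2}\ell_0^{-j},
\qquad j\ge0 .
\end{equation}

\subsection{The connection}

On $\Omega_\ep$ define
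$$
\phi=\phi_0+\chi(4s/\sigma)\,(\phi_1-\phi_0)\quad\hbox{in }T',\qquad
\phi=\phi_0\quad\hbox{elsewhere},
$$
and let $w$ and $A$ be given by Eq.~(\ref{ansatz}).

The function $\phi$ is smooth where $y\notin K$, since there it equals
$\phi_1$ near $\{x=0\}$. Near a point with $y\in K$ and $(x,t)\ne0$,
$\omega_0$ is bounded below. Since $\psi$ vanishes faster than every
power of $d$, Eq.~(\ref{diff}) shows that the same is true of all
derivatives of $\phi-\phi_0$. So $\phi$ is smooth near such a point as
well. Hence $A$ is smooth outside $\{0\}\times\{0\}\times K$.

The error $\E(w)$ is supported in the shell
$$
\Sigma=\{y\notin K,\ \sigma/4\le s\le\sigma/2\}\cap\Omega_\ep .
$$
Call a function \emph{tame} if on $\Sigma$ each of its derivatives is
bounded by a constant times some power of $1/d$. Call it
\emph{negligible} if on $\Sigma$ each of its derivatives is
$O(\mu d^l)$ for every $l$. Here the constants may depend on $\ep$ and
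$\eta$, but not on $\mu$. The product of a tame function and a
negligible one is negligible.

On $\Sigma$ we have $\omega_0\ge\sigma/4$. So $w_0$ and $1/r$ are tame,
and $w-w_0$ is negligible by Eq.~(\ref{diff}). As $\E(w_0)=0$, the
error $\E(w)$ is negligible too. Note also that
$0\le s\phi\le1+C\eta$ everywhere. For small $\mu$,
Eq.~(\ref{grad}) thus gives
\begin{equation}\label{bounds}
-\tfrac12\le w\le1,\qquad r|\nabla_zw|\le C\eta,\qquad
r|\nabla w|\le C\qquad\hbox{on }\Omega_\ep\cap\{r>0\}.
\end{equation}
In particular $|F_A|\le C/r^2$, which is locally square integrable.

Let $y_0\in K$. At distance $O(\lambda)$ from $(0,0,y_0)$ we have
$\sigma=O(\lambda^4)$. So on a compact subset of $\{x\ne0\}$ and for
small $\lambda$,
$$
w(\lambda x,\lambda t,y_0+\lambda y)=w_0(\lambda r,\lambda t)
=O(\lambda^2).
$$
By interior estimates for $\E(w_0)=0$, the convergence to zero is
smooth. Thus the rescalings of $A$ converge to $\Theta$. In particular
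$|F_A|$ is unbounded near $(0,0,y_0)$, and this point is singular in
every gauge.

\subsection{The metric}

On $\Sigma$ we have $1-w=s\phi\ge c\sigma$. For small $\mu$,
Eq.~(\ref{nondeg}) also gives $|w|+|\nabla w|\ge c\sigma^2$ there.
Hence $(1-w^2)^{-1}$ and $(w^2+|\nabla w|^2)^{-1}$ are tame. Writing
$\E=\E(w)$, we define
$$
\theta=-\frac{\E}{w^2+|\nabla w|^2},\qquad p=w\theta,\qquad
q=p+\frac{s\,(\theta w-\theta\E-\nabla\theta\cdot\nabla w)}{8(1-w^2)}
$$
near $\Sigma$, and extend these functions by zero. They are negligible
and supported in $\Sigma$. Since
$\E+\theta|\nabla w|^2=-\theta w^2$, the left side of Eq.~(\ref{YM})
equals
$$
w\Big(-\theta w+\theta\E+\nabla\theta\cdot\nabla w
+\frac{8(q-p)(1-w^2)}{s}\Big)=0 .
$$

For small $\mu$, Eq.~(\ref{pq}) defines negligible functions $\alpha$
and $\beta$ supported in $\Sigma$. The components of $g-g_0$ in the
coordinates $(x,z)$ are then negligible. They vanish near $\{x=0\}$
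when $y\notin K$, and vanish to infinite order as $y$ approaches $K$.
So $g$ is a smooth metric on $\Omega_\ep$, and $g\to g_0$ in every
$C^m$ as $\mu\to0$. We take $\mu$ so small that
$|\alpha|,|\beta|\le\eta$.

By Lemma \ref{identities}, $A$ is Yang--Mills for $g$ on $\{r>0\}$. By
continuity, it is Yang--Mills wherever it is smooth.

\section{The energy analysis}

Let $B$ be a connection with singularities on $\Omega_\ep$, smooth
outside $S$ and isomorphic to $A$ outside a compact set $Z$. We show
that it has no less energy than $A$.

\subsection{The radial gauge}

For a set $Y$, let
$\widehat Y=\{(\tau x,z):(x,z)\in Y,\ 0\le\tau\le1\}$. Then
$\widehat Z$ is compact in $\Omega_\ep$, and
$$
S'=\widehat{S\cap Z}\cup\{x=0\}
$$
is closed. Since $\Ha^{N-3}(S)=0$, we have $\Ha^{N-2}(S')=0$.

The outward radial segment from a point outside $S'$ avoids $S$. Near
$r=\ep$ the bundle of $B$ is identified with the product bundle. Extend
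this identification inward by $B$-parallel transport along the radial
segments. Since $A(\partial_r)=0$, we obtain
$$
B=A+a,\qquad a(\partial_r)=0,
$$
where $a$ is smooth outside $S'$ and vanishes outside $\widehat Z$. Put
$$
G=F_B-F_A=d_Aa+a\wedge a .
$$
It is square integrable, because $F_A$ and $F_B$ are square integrable
on $\widehat Z$.

Write $a=b+b'$, where $b$ is a one-form on the unit sphere $\mr S^9$
depending on $(r,z)$, and $b'$ is the $dz$ part. The contraction of $G$
with $\partial_r$ is $\partial_rb+\partial_rb'$. So, in the metric
$g_0$,
$$
|a|^2=r^{-2}|b|^2+|b'|^2,\qquad
|G|^2\ge r^{-2}|\partial_rb|^2+|\partial_rb'|^2 .
$$
If $f$ is smooth on $(0,\ep)$ and vanishes near $\ep$, Hardy's
inequality says
$$
\int_0^\ep r^7|f'|^2\,dr\ge9\int_0^\ep r^5|f|^2\,dr,\qquad
\int_0^\ep r^9|f'|^2\,dr\ge16\int_0^\ep r^7|f|^2\,dr .
$$
No condition at $r=0$ is needed, since the boundary term there has the
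favourable sign. Almost every radial segment avoids $S'$. Applying the
two inequalities to $b$ and $b'$, and using $|\alpha|,|\beta|\le\eta$,
we get
\begin{equation}\label{hardy}
\int|G|_g^2\,dv_g\ge(9-C\eta)\,I,\qquad
I:=\int\frac{|a|_{g_0}^2}{r^2}\,dv_{g_0}.
\end{equation}
In particular $I$ is finite.

\subsection{The comparison}

We have, pointwise,
\begin{equation}\label{pointwise}
|F_B|_g^2-|F_A|_g^2=|G|_g^2+2\langle F_A,a\wedge a\rangle_g
+2\langle F_A,d_Aa\rangle_g .
\end{equation}

Consider the second term. Let $e_1,\dots,e_9$ be an orthonormal basis
of $\nu^\perp$, and $e_{10}=\nu$. By Eq.~(\ref{curv}),
$F_A(e_i,e_j)=(1-w^2)r^{-2}e_{ij}$ for $i,j\le9$. The components of
$F_A$ with a $dr$ do not contribute, because $a(\partial_r)=0$. The
remaining components are bounded by $|\nabla_zw|/r$. So
Eqs.~(\ref{alg}) and (\ref{bounds}) give
\begin{equation}\label{quadratic}
\int2\,|\langle F_A,a\wedge a\rangle_g|\,dv_g\le(8+C\eta)\,I .
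\end{equation}

The third term equals $2\langle F_A,G-a\wedge a\rangle_g$, so it is
integrable. We claim that its integral is zero. If $\zeta$ is a
Lipschitz function vanishing near $S'$, then the Yang--Mills equation
gives $\int\langle F_A,d_A(\zeta a)\rangle_g\,dv_g=0$. As
$|F_A|\le C/r^2$, it follows that
$$
\Big|\int\zeta\,\langle F_A,d_Aa\rangle_g\,dv_g\Big|
\le C\,I^{1/2}\Big(\int_{\widehat Z}\frac{|d\zeta|^2}{r^2}\Big)^{1/2}.
$$
For $\lambda>0$, the compact set $S'\cap\{r\ge\lambda\}$ has
$\Ha^{N-2}$ measure zero, hence zero capacity \cite[\S4.7]{EG}. So
there are Lipschitz functions $0\le\zeta_j\le1$ vanishing near it, with
$\zeta_j\to1$ almost everywhere and $\|d\zeta_j\|_{L^2}\to0$. Take
$\zeta=\zeta_j\,(1-\chi(r/\lambda))$ and let $j\to\infty$. The last
integral becomes $O(\lambda^6)$. Letting $\lambda\to0$ proves the
claim.

Combining Eqs.~(\ref{hardy}), (\ref{pointwise}) and (\ref{quadratic}),
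we conclude that
$$
\fbox{$\displaystyle\int_Z\big(|F_B|_g^2-|F_A|_g^2\big)\,dv_g
\ge(1-C\eta)\,I .$}
$$
We fix $\eta$ so that $C\eta<1$. Then $A$ is energy minimizing, and
equality forces $a=0$ outside $S'$.

\vskip 10pt The four statements of Theorem \ref{main} are now proved on
$\Omega_\ep$, where $\ep$ does not depend on $K$. Apply this to the set
$\ep K$, pull back by the dilation with factor $\ep$, and multiply the
metric by $\ep^{-2}$. For $\mu$ small enough, this gives Theorem
\ref{main} on $\Omega$.

\appendix
\section{Proof of Lemma \ref{background}}

All functions here depend only on $(r,t)$, and are viewed on
$\bb R^{13}=\bb R^{12}\times\bb R$ unless we say otherwise. The
operator that models the linearization of $Q$ at $P$ is
\begin{equation}\label{L}
L=\omega_0\Delta-8r\partial_r
=\omega_0\Big(\partial_r^2+\frac3r\partial_r+\partial_t^2\Big)
+\frac{8t^4}{r}\,\partial_r .
\end{equation}
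The operator in parentheses is the Laplacian of
$\bb R^5=\bb R^4\times\bb R$.

For a point $X$ with $0<\varrho(X)\le1$, let $B_X$ be the ball of
radius $\frac1{10}\omega_0(X)^{1/2}$ about $X$. On $B_X$, both
$\omega_0$ and $\varrho$ are comparable to their values at $X$. Let
$|f|_{j,X}$ be the $C^{j,1/2}$ norm of $f$ after $B_X$ is rescaled to
the unit ball. After this rescaling, $L$ is uniformly elliptic with
uniformly smooth coefficients. So the interior Schauder estimates
\cite{GT} hold with constants independent of $X$. Put
$$
\|F\|=\sup_X\varrho(X)^{-11/2}\,|F|_{0,X}.
$$

\begin{claim}
There are $\varrho_*>0$ and a linear operator $R$, defined on the
functions $F$ supported in $\{\varrho\le\varrho_*\}$ with
$\|F\|<\infty$, such that
$$
|RF|_{2,X}\le C\varrho^5\|F\|,\qquad
|LRF-F|_{0,X}\le C\varrho^{15/2}\|F\|
$$
whenever $0<\varrho=\varrho(X)\le\varrho_*/2$.
\end{claim}

\noindent{\bf Proof of the claim}. We may assume $\|F\|=1$. We first
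solve near the $t$-axis, on the double cone
$$
\Gamma=\{r<4\kappa|t|,\ 0<|t|<4\varrho_*\},
$$
where $\varrho_*\ll\kappa\ll1$ are fixed constants. Let
$b=t^6\omega_0^{-1/4}$. On $\Gamma$ we have
$c\varrho^{11/2}\le b\le\varrho^5$ and $|\partial_t^2b|\le Cb/t^2$. A
direct computation gives
$$
Lb=-\frac14\Big(24-21\,\frac s{\omega_0}\Big)b+\omega_0\,\partial_t^2b
\le-\frac34\,b+C\,\frac{\omega_0}{t^2}\,b\le-\frac12\,b,
$$
since $\omega_0/t^2\le16(\kappa^2+\varrho_*^2)$.

Solve $Lf=F$ on $\Gamma\cap\{|t|>1/j\}$ with zero boundary values. The
operator $L$ has no term of order zero, so the maximum principle gives
$|f|\le Cb$. It also shows that the solutions for $j$ and for $j'>j$
differ by $O(j^{-5})$. Their limit $f_1$ depends linearly on $F$ and
solves $Lf_1=F$ on $\Gamma$. By the Schauder estimates,
$|f_1|_{2,X}\le Cb(X)$ for $r\le3\kappa|t|$, $|t|\le3\varrho_*$.

Now put
$$
\chi_1=\chi\Big(\frac r{\kappa|t|}\Big),\qquad
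F_2=\chi\Big(\frac\varrho{\varrho_*}\Big)\big(F-L(\chi_1f_1)\big).
$$
The function $F_2$ is supported in
$\{r\ge\kappa|t|,\ \varrho\le2\varrho_*\}$. There $\omega_0$ is
comparable to $\varrho^2$, and $b\le C\varrho^{11/2}$. Hence
$\|F_2\|\le C$.

View $F_2/\omega_0$ as a function on $\bb R^5$. It has compact support
and is $O(\varrho^{7/2})$. Let $\mathcal N$ be the fundamental solution
of the Laplacian on $\bb R^5$. Let $\mathcal N_5(X,Y)$ be the Taylor
polynomial of degree five of $X\mapsto\mathcal N(X-Y)$ at $X=0$; it is
harmonic in $X$. Define
$$
f_2(X)=\int_{\bb R^5}\big(\mathcal N(X-Y)-\mathcal N_5(X,Y)\big)
\frac{F_2}{\omega_0}(Y)\,dY .
$$
The kernel is $O(|X|^6|Y|^{-9})$ for $|Y|\ge2|X|$, and is
$O(|X-Y|^{-3}+|X|^5|Y|^{-8})$ for $|Y|\le2|X|$. So the integral
converges, $|f_2|\le C\varrho^{11/2}$, and the Laplacian of $f_2$ on
$\bb R^5$ is $F_2/\omega_0$.

Apply the Schauder estimates on balls of radius comparable to
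$\varrho$. In the cone $r<\kappa|t|$ the function $f_2$ is harmonic, so
all its derivatives obey the scale invariant bounds, and it is even in
$r$. Therefore, as a function on $\bb R^{13}$,
$$
|f_2|_{2,X}\le C\varrho^{11/2},\qquad
|r^{-1}\partial_rf_2|_{0,X}\le C\varrho^{7/2}.
$$
Set $RF=\chi_1f_1+f_2$. For $\varrho\le\varrho_*$, Eq.~(\ref{L}) gives
$LRF-F=8t^4r^{-1}\partial_rf_2$. The claim follows.

\vskip 10pt We can now solve the nonlinear equation. Expanding $Q$, we
have
$$
Q(P+f)=Lf+Q(P)+Q_1(f),
$$
where
\begin{eqnarray*}
Q(P)&=&P\Delta P-2|\nabla P|^2,\\
Q_1(f)&=&(P-t^4+f)\Delta f+f\Delta P-4\nabla P\cdot\nabla f
-2|\nabla f|^2 .
\end{eqnarray*}
Clearly $|Q(P)|_{0,X}\le C\varrho^6$. Suppose
$|f|_{2,X}\le C\varrho^5$. Since $|P-t^4|_{0,X}\le C\omega_0\varrho^2$
and $\omega_0\ge\varrho^4/2$, we get
$$
|Q_1(f)|_{0,X}\le C\big(\varrho^7+\varrho^8\omega_0^{-1/2}
+\varrho^{10}\omega_0^{-1}\big)\le C\varrho^6 .
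$$
As $Q_1$ is a sum of linear and quadratic terms, the corresponding
Lipschitz bound holds too.

Let $\varrho_0\ll\varrho_*$, and consider the Banach space of functions
$F$ supported in $\{\varrho\le2\varrho_0\}$ with $\|F\|<\infty$. On its
unit ball define
$$
\Phi(F)=-\chi\Big(\frac\varrho{\varrho_0}\Big)
\big((LRF-F)+Q(P)+Q_1(RF)\big).
$$
By the claim and the estimates above,
$$
\|\Phi(F)\|\le C\varrho_0^{1/2},\qquad
\|\Phi(F)-\Phi(F')\|\le C\varrho_0^{1/2}\|F-F'\| .
$$
So $\Phi$ has a fixed point $F$ when $\varrho_0$ is small. On
$\{0<\varrho<\varrho_0\}$, the equation $F=\Phi(F)$ says that
$Q(P+RF)=0$.

Put $v_0=P+RF$. Then Eq.~(\ref{v0}) is the first estimate of the claim.
It shows that $s+v_0>0$ for small $\varrho>0$, so $v_0$ is smooth there
by elliptic regularity. It also shows that $v_0$ and its first two
derivatives tend to zero at the origin. Hence $v_0$ is $C^2$ on the
whole ball, and $Q(v_0)=0$ at the origin by continuity. This proves
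Lemma \ref{background}.

\end{document}
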